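\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
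\newtheorem{prp}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newenvironment{prf}{\noindent{\it Proof}\ \ }{\hfill$\Box$\par\medskip}
\newenvironment{prfn}[1]{\noindent{\it Proof of #1}\ \ }{\hfill$\Box$\par\medskip}

\begin{document}
\title{Lax Pairs and Bihamiltonian Structures of Evolutionary Partial Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we prove that, under explicit non-degeneracy conditions, a system of evolutionary PDEs in one spatial dimension has a Lax pair if and only if it has a bihamiltonian structure. The Hamiltonian operators are allowed to be ratios of differential operators. The order and the number of components of the system are arbitrary, and no normal form of the Lax pair is assumed. For a system with a Lax pair we find all its Hamiltonian structures. They are given by a residue formula, are pairwise compatible, and correspond bijectively to the meromorphic vector fields on a compact Riemann surface that is canonically attached to the system. We also prove that the Lax pair is unique, and that the Riemann surface is invariant under reciprocal transformations, including those that change the time variable.
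\end{abstract}

\tableofcontents

\section{Introduction}

The integrability of a system of evolutionary PDEs
\begin{equation}\label{sys}
\frac{\p u^i}{\p t}=X^i(u,u_x,u_{xx},\dots),\quad i=1,\dots,n
\end{equation}
is usually explained by one of two structures. The first one is a Lax pair \cite{Lax,ZS}, that is, a representation of the system as a zero curvature condition
\[
[\p_x+A(\lambda),\,\p_t+B(\lambda)]=0,
\]
where $A,B$ take values in a Lie algebra and depend on a spectral parameter. The second one is a bihamiltonian structure \cite{Ma}, that is, a pair of compatible Poisson brackets preserved by the system. The classical soliton equations have both, and it has long been expected that each of them should imply the other.

A general statement of this kind has to admit nonlocal brackets, because reciprocal transformations preserve Lax pairs and destroy the locality of Hamiltonian operators. Liu and Zhang \cite{LZ} introduced the class of Jacobi structures and proved that it is stable under the reciprocal transformations that fix the time variable. They asked what happens when the time variable is changed as well, and conjectured that the KdV equation has only four independent Jacobi structures. For formal deformations of semisimple pencils of hydrodynamic type, reciprocal transformations were studied further in \cite{LSV,LWZ}. Jacobi structures of finite order are weakly nonlocal in the sense of Maltsev and Novikov \cite{MN}, so they belong to the class of \emph{rational} Hamiltonian operators of De Sole and Kac \cite{DSK}. This is the class that we use.

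The passage from Lax pairs to Hamiltonian structures is well understood when the phase space consists of all Lax operators of a prescribed shape. This is the setting of the Drinfeld--Sokolov reduction \cite{DS}, of the $r$-matrix method \cite{RS}, and of the universal symplectic form of Krichever and Phong \cite{KP,Kr}; see also \cite{CY}. There are also effective procedures that look for a recursion operator starting from a Lax pair \cite{GKS,Sak,Mar2}. For an arbitrary system, three difficulties remain.
\begin{itemize}
\item The system may describe only a part of such a phase space, cut out by differential constraints of unknown nature. Two-forms can be restricted to it, but they may become degenerate and their compatibility may be lost.
\item A construction of Hamiltonian structures does not tell whether there are other ones, or whether another Lax pair would give the same result.
\item In the opposite direction, the recursion operator of a bihamiltonian system satisfies a Lax equation, but this equation may carry no information on the solutions. This happens for linear systems.
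\end{itemize}

The aim of the present paper is to resolve these difficulties. Our standing assumption is that the system has no characteristic integrals. It holds, for example, for every system of order at least two with an invertible leading matrix. By a Lax pair we mean a zero curvature representation with values in a simple Lie algebra which is algebraic in $\lambda$ and satisfies two rank conditions (Definition \ref{dfn-lax}). They express that the pair does not reduce to a subalgebra and that it detects all the unknown functions.

We prove that for a system with a Lax pair the recursion operators form the field of meromorphic functions on a compact Riemann surface $\Gamma_0$. The Hamiltonian structures of the system are, apart from zero, exactly the inverses of the operators
\begin{equation}\label{intro}
\sum_p\res_p\ \nu\ \ell_A^\dagger\circ(\p_x+\ad A)^{-1}\circ\ell_A ,
\end{equation}
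where $\ell_A$ is the linearization of $A$ and $\nu$ is a nonzero meromorphic differential on $\Gamma_0$. Any two of them are compatible, and the Lax pair is unique up to gauge transformations and changes of the spectral parameter. Conversely, we prove that a bihamiltonian system has a Lax pair if and only if its linearization is irreducible and it preserves no nonzero symmetric tensor of the same type as a Hamiltonian operator.

The idea of taking residues as in \eqref{intro} is due to Krichever and Phong. What is new is that the result is always nondegenerate, that the brackets are always compatible, and that there are no other ones. The characteristic elements that we use were introduced by Marvan and Sakovich \cite{Mar1,Sak}. For scalar equations the commutativity of recursion operators is familiar from the theory of formal symmetries \cite{MSS}. The appearance of the spectral curve in the algebra of recursion operators was observed for elliptic models by Demskoi and Sokolov \cite{DeS}; see also \cite{Car}.

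The paper is organized as follows.

In Section 2, we define the objects mentioned above and describe them by modules over a ring of differential operators. We study the Galois group of a zero curvature representation and construct a residue pairing.

In Section 3, we state and prove the main results, Theorems \ref{thm-main} and \ref{thm-equiv}. The key step is Proposition \ref{prp-pi}, which bounds the noncommutativity of recursion operators. We then apply the theorems to reciprocal transformations.

In Section 4, we consider the KdV equation, for which we confirm the conjecture of Liu and Zhang for Jacobi structures of finite order, and reductions of the AKNS systems. Section 5 contains some concluding remarks.

\section{Differential modules of an evolutionary system}

\subsection{Differential functions and rational operators}

Let $u^{i,s}$ $(1\le i\le n,\ s\ge0)$ be the jet variables, $u^{i,0}=u^i$. We fix an algebraically closed field $\K\supset\C(u^{i,s})$ with commuting derivations $\p_{i,s}$ that extend $\p/\p u^{i,s}$. We require that each element is annihilated by almost all $\p_{i,s}$, and that their common kernel is $\C$. For example, $\K$ can be the algebraic closure of the field of rational functions, or of the field of meromorphic germs that depend on finitely many jet variables. Tensor products without a subscript are taken over $\C$. For $Y\in\K^n$ put
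\[
\p=\sum u^{i,s+1}\p_{i,s},\qquad D_Y=\sum\p^s(Y^i)\,\p_{i,s}.
\]
The relation $[\p_{i,s+1},\p]=\p_{i,s}$ shows that $\ker\p=\C$. We write $\int f\,dx$ for the class of $f$ in $\K/\p\K$. The linearization of a vector-valued function $f$ is the differential operator $\ell_f$ with $\ell_fY=D_Yf$. Throughout the paper we fix a system \eqref{sys} with $X\in\K^n$, and put $\p_t=D_X$, $\ell=\ell_X$.

Let $\Omega^p$ be the space of $p$-forms in the $du^{i,s}$ with coefficients in $\K$. The derivations $\p,\p_t$ act on it as Lie derivatives.

\begin{lem}\label{lem-forms}
i) For any square matrix $A$ of functions, the operator $\p+A$ is injective on vector-valued forms of positive degree.

ii) If $0\ne\alpha\in\Omega^1$ and $\alpha\wedge d\alpha=0$, then $\alpha(\p)\neq0$.
\end{lem}
\begin{prf}
Let $s$ be the largest index such that some $du^{i,s}$ occurs in $\omega\ne0$. The contraction of $(\p+A)\omega$ with $\p_{i,s+1}$ equals the contraction of $\omega$ with $\p_{i,s}$, which is not zero. This proves i). If $\alpha(\p)=0$ in ii), then contracting $\alpha\wedge d\alpha$ with $\p$ gives $\alpha\wedge\p\alpha=0$. So $\p\alpha$ is a multiple of $\alpha$, which contradicts i).
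\end{prf}

Let $\D=\K[\p]$ and let $\Q$ be its skew field of fractions. For a matrix $L$ over $\Q$ we denote by $L^\dagger$ its formal adjoint and put $L_t=[\p_t,L]$.

Every $P\in\Mat_n(\Q)$ can be written as $P=UV^{-1}$ with $U,V\in\Mat_n(\D)$. Suppose that $P^\dagger=-P$. For $\phi_1,\phi_2,\phi_3\in\K^n$ put $Y_a=U\phi_a$, $\xi_a=V\phi_a$, $D_a=D_{Y_a}$. The \emph{Jacobi identity} for $P$ is the condition
\begin{equation}\label{jac}
J=\sum_{\mathrm{cyclic}}\int\bigl(D_1(\xi_2)\cdot Y_3+\xi_2\cdot D_3(Y_1)\bigr)\,dx=0 .
\end{equation}
This is Dorfman's condition for a Dirac structure \cite{Dor}. It is the usual Jacobi identity when $V=1$, and it is shown in \cite{DSK} to be equivalent to the Jacobi identity of a nonlocal Poisson vertex algebra.

The condition does not depend on the choice of $U,V$. Indeed, the terms containing $D_a\phi_b$ cancel because $U^\dagger V+V^\dagger U=0$, so $J=\int\phi_1\cdot\beta(\phi_2,\phi_3)\,dx$ for a bidifferential operator $\beta$. If $J$ vanishes after the substitution $\phi_1\mapsto K\phi_1$ with $K$ invertible over $\Q$, then $K^\dagger\beta=0$, so $\beta=0$. The same applies to $\phi_2,\phi_3$, and any two denominators have a common right multiple.

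\begin{dfn}
An operator $R\in\Mat_n(\Q)$ is a recursion operator of \eqref{sys} if $R_t=[\ell,R]$. An operator $P\in\Mat_n(\Q)$ is called invariant if
\begin{equation}\label{inv}
P_t=\ell P+P\ell^\dagger .
\end{equation}
A Hamiltonian structure of \eqref{sys} is an invariant skew-adjoint operator that satisfies the Jacobi identity. Two Hamiltonian structures are compatible if all their linear combinations are Hamiltonian structures.
\end{dfn}

Thus, as in \cite{KKV}, a Hamiltonian structure of a system is a Poisson bracket preserved by its flow. The Hamiltonians are discussed in Proposition \ref{prp-ham}.

\subsection{The adjoint linearization and its characteristics}

Let $\D_2=\K[\p,\p_t]$. For a $\D_2$-module $N$ we put $N_\Q=\Q\otimes_\D N$. This is a module over $\Q[\p_t]$, and the kernel of $N\to N_\Q$ is called the torsion of $N$. We attach to the system the $\D_2$-module
\[
\T=\bigoplus_{i=1}^n\D\,\theta_i,\qquad \p_t\theta=-\ell^\dagger\theta,\qquad\theta=(\theta_1,\dots,\theta_n)^T .
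\]
The following facts are immediate from this formula. The $\Q$-linear map $\theta\mapsto R^\dagger\theta$ is an endomorphism of the $\Q[\p_t]$-module $\T_\Q$ if and only if $R$ is a recursion operator. A form on $\T_\Q$ with values in $\Q$ is called sesquilinear if $(La,L'b)=L(a,b)L'^\dagger$, and invariant if $(a,b)_t=(\p_ta,b)+(a,\p_tb)$. In terms of its matrix $S_{ij}=(\theta_i,\theta_j)$, invariance means
\begin{equation}\label{invS}
S_t+\ell^\dagger S+S\ell=0 .
\end{equation}
For invertible $S$ this is the equation \eqref{inv} for $S^{-1}$.

\begin{dfn}
The system \eqref{sys} is irreducible if the $\Q[\p_t]$-module $\T_\Q$ is simple.
\end{dfn}
In other words, the linearized system cannot be made block triangular by a matrix over $\Q$. Every scalar equation is irreducible.

We filter $\D_2$ by order, so that $\gr\D_2=\K[\xi,\tau]$, where $\xi,\tau$ are the symbols of $\p,\p_t$. The characteristic variety $\Ch(N)\subset\K^2$ of a finitely generated $\D_2$-module is the support of $\gr N$ for any good filtration \cite{Bj}. It does not increase when we pass to subquotients of $N^k$. It does not change when $N$ is tensored over $\K$ with a nonzero module of finite dimension. The filtration of $\T$ has linear growth, so $\Ch(\T)$ is a finite union of lines through the origin.

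\begin{dfn}
A characteristic integral of \eqref{sys} is a nonzero form $\alpha\in\Omega^1$ such that $\alpha\wedge d\alpha=0$ and $(\alpha(\p),\alpha(\p_t))\in\Ch(\T)$.
\end{dfn}
In the analytic setting such a form is locally proportional to the differential of a function that is constant along one family of characteristics. The Riemann invariants of a system of hydrodynamic type and the integrals of the Liouville equation are examples.

\begin{lem}\label{lem-sep}
If $\ell$ has order $m\ge2$ and its leading coefficient is invertible, then the system has no characteristic integrals.
\end{lem}
\begin{prf}
The relation $\p_t\theta+\ell^\dagger\theta=0$ gives $\xi^m\theta_i=0$ in $\gr\T$. So $\Ch(\T)$ is the line $\xi=0$, and Lemma \ref{lem-forms} ii) applies.
\end{prf}

We will use Gabber's theorem \cite{Gab} in the following form. Consider a filtered $\C$-algebra whose associated graded algebra is commutative and Noetherian, and a module $N$ with a good filtration. Then the ideal of every irreducible component of the support of $\gr N$ is closed under the Poisson bracket of symbols.

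\subsection{Lax pairs}

Let $\FF$ be the algebraic closure of $\C(\lambda)$. For a subfield $\C\subset F\subset\FF$ put $\RR_F=\K\otimes F$, and put $\RR=\RR_\FF$. The elements of $\RR$ are finite sums of differential functions multiplied by algebraic functions of $\lambda$. Let $\LL$ be the algebraic closure of the field of fractions of $\RR$. All our derivations act trivially on $\FF$ and extend to $\LL$.

Let $\g$ be a simple complex Lie algebra with Killing form $\la\ ,\ \ra$. A \emph{zero curvature pair} is a pair $A,B\in\g\otimes\RR$ such that the operators
\[
\nabla=\p+\ad A,\qquad\nabla_t=\p_t+\ad B
\]
commute, that is, $A_t=\nabla B$. They make $M=\g\otimes\RR$ a module over $\D_2\otimes\FF$, which we call the adjoint module. A gauge transformation is an automorphism $\phi$ of the Lie algebra $M$ over $\RR$. It replaces $\nabla,\nabla_t$ by $\phi\nabla\phi^{-1},\phi\nabla_t\phi^{-1}$.

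Integration by parts writes each $\g$-valued one-form uniquely as $\sum m_i\,du^i+\nabla\gamma$. In particular
\begin{equation}\label{char}
dA=\sum_iC_i\,du^i+\nabla\gamma,\qquad C_i=\sum_{s\ge0}(-\nabla)^s(\p_{i,s}A).
\end{equation}
The $C_i$ are called the characteristic elements. Their basic properties are the following.

\begin{lem}[\cite{Mar1,Sak}]\label{lem-C}
The map $\theta_i\mapsto C_i$ defines a homomorphism of $\D_2$-modules $C:\T\to M$. A gauge transformation $\phi$, over $\RR$ or over $\LL$, replaces $C$ by $\phi\,C$.
\end{lem}
\begin{prf}
Applying $d$ to $A_t=\nabla B$ we get
\begin{equation}\label{lin}
\nabla_t\,dA=\nabla\,dB .
\end{equation}
So $\sum(\nabla_tC_i)\,du^i+\sum C_j\,dX^j$ lies in the image of $\nabla$. After integration by parts this says that the $C_i$ satisfy the defining relations of $\T$. For the second claim write $\phi^{-1}d\phi=\ad\beta$. Since $[d,\nabla]=\ad dA$, the new potential $A'$ satisfies $dA'=\phi(dA-\nabla\beta)$.
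\end{prf}

\begin{dfn}\label{dfn-lax}
A zero curvature pair is called a Lax pair if the elements $\nabla^kC_i$ $(1\le i\le n,\ k\ge0)$
\begin{itemize}
\item[(L1)] span $\g\otimes\LL$ over $\LL$;
\item[(L2)] are linearly independent over $\K$.
\end{itemize}
\end{dfn}
The condition (L2) says that $C$ is injective. Without such a condition one could add to the system the heat equation for a new unknown function and keep the same pair. For irreducible systems the meaning of the two conditions is explained by Lemmas \ref{lem-adj} and \ref{lem-tri} below.

\subsection{The Galois group}

By a \emph{connection} over $\RR_F$ we mean a module over $\D_2\otimes F$ which is finitely generated over $\RR_F$. We denote the action of $\p,\p_t$ on it by $\nabla,\nabla_t$. We recall some standard facts, see \cite{An} and \cite[Theorem 3.2]{DM}.

Since $\ker\p=\C$, the ring $\RR_F$ has no nontrivial differential ideals, and every connection is a projective $\RR_F$-module. In particular, connections have finite length and their spaces of homomorphisms are finite dimensional over $F$. The tensor category generated by a connection $N$ over $\RR$ is equivalent to the category of representations of a linear algebraic group $G$ over $\FF$. This is the Galois group of $N$, and $N$ corresponds to a faithful representation.

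There is a $G$-torsor over $\operatorname{Spec}\RR$ with the following property. Each of its points over an extension of $\RR$ gives a pair $A',B'$ with values in $\Lie G$. Over this extension, it identifies the connection of every representation $\rho$ with $(\p+\rho(A'),\p_t+\rho(B'))$, compatibly with morphisms and tensor products. A point over $\LL$ always exists.

\begin{lem}\label{lem-gal}
i) Every finite \'etale cover of $\operatorname{Spec}\RR$ is trivial.

ii) The group $G$ is connected. If it is semisimple, then the torsor has a point over $\RR$.
\end{lem}
\begin{prf}
The scheme $\operatorname{Spec}\RR$ is the limit of the curves $U_\K$, where $U$ runs over the smooth affine complex curves with $\C(U)\subset\FF$. A cover or a torsor comes from one of the $U_\K$. In characteristic zero the fundamental group of a smooth curve does not change under extensions of algebraically closed fields \cite[XIII]{SGA}. So a finite \'etale cover of $U_\K$ comes from a cover of $U$, and it splits in the limit. This proves i).

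By i) the induced $G/G^0$-torsor has a point over $\RR$. As $\Lie(G/G^0)=0$, all representations of $G/G^0$ correspond to trivial connections, so $G=G^0$. Finally, a torsor under a connected semisimple group on a smooth affine curve over an algebraically closed field is trivial \cite{DSi}.
\end{prf}

We call a zero curvature pair \emph{full} if the Galois group of its adjoint module is the adjoint group of $\g$.

\begin{lem}\label{lem-adj}
i) A pair satisfies (L1) if and only if it is full and $C\ne0$.

ii) The adjoint module of a full pair is simple, and its endomorphisms are the elements of $\FF$. Every isomorphism between the adjoint modules of two full pairs is an $\FF$-multiple of an isomorphism of Lie algebras.
\end{lem}
\begin{prf}
The bracket is a morphism of connections. So $G$ is a connected subgroup of $\operatorname{Aut}\g$, and a gauge transformation over $\LL$ brings $A,B$ into $\Lie G$. After that all the $\nabla^kC_i$ take values in $\Lie G$. Hence (L1) implies $\Lie G=\g\otimes\FF$. The assertion ii) holds because the adjoint representation is irreducible and $\dim\Hom_\g(\wedge^2\g,\g)=1$. If the pair is full and $C\ne0$, then the submodule $\FF\,C(\T)$ equals $M$, which gives (L1).
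\end{prf}

\begin{lem}\label{lem-tri}
Let the system be irreducible. Then a full pair has exactly one of the following properties.
\begin{itemize}
\item[a)] It is a Lax pair.
\item[b)] $C\neq0$, and the pair is gauge equivalent to one that does not depend on $\lambda$.
\item[c)] $A=\gamma(\p)$, $B=\gamma(\p_t)$ for some $\gamma\in\g\otimes\Omega^1\otimes\FF$ with $d\gamma+\frac12[\gamma,\gamma]=0$.
\end{itemize}
The property c) is equivalent to $C=0$.
\end{lem}
\begin{prf}
Suppose that $C$ is nonzero and not injective. By irreducibility $C(\T)$ is finite dimensional over $\K$. Let $W\subset C(\T)$ be a simple $\D_2$-submodule. Then $\End W=\C$, so $W\otimes\FF$ is simple and maps isomorphically onto $M$. The space
\[
\Hom(\wedge^2M,M)=\Hom(\wedge^2W,W)\otimes\FF
\]
is one dimensional. So after multiplying $W$ by an element of $\FF$ we may assume that it is closed under the bracket. Since $\K$ is algebraically closed, $W\cong\g\otimes\K$ as a Lie algebra, and we obtain b). Conversely, b) implies $\dim_\K C(\T)<\infty$, which excludes a).

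If c) holds, then Cartan's formula gives $dA=\nabla\gamma$, so $C=0$. Conversely, let $dA=\nabla\gamma$. Then $\nabla$ annihilates $d\gamma+\frac12[\gamma,\gamma]$, and by \eqref{lin} it annihilates $dB-\nabla_t\gamma$. Both forms vanish by Lemma \ref{lem-forms}. Cartan's formula now shows that $d+\ad\gamma$ annihilates
\[
y=A-\gamma(\p),\qquad y'=B-\gamma(\p_t).
\]
It follows that $\ad[y,y']=[\nabla,\nabla_t]=0$, and then that $\nabla,\nabla_t$ annihilate $y,y'$. Since $M$ is simple of rank greater than one, $y=y'=0$.
\end{prf}

\subsection{The residue pairing}

Let $F\subset\FF$ be the field of meromorphic functions on a compact Riemann surface $\Gamma$. Let $N$ be a connection over $\RR_F$, and let $N^*$ be its dual. Choose a basis of $N$ over the field of fractions of $\RR_F$, and write $\nabla=\p+\mathsf A$, $\nabla_t=\p_t+\mathsf B$.

Let $p\in\Gamma$ be a point with a local parameter $z$. Expanding $\mathsf A$ at $p$, we regard $\nabla$ as a matrix over the skew field $\Q((z))$, in which $z$ is central. This matrix is invertible, since it is already invertible over the skew field of fractions of $\K((z))[\p]$. For almost all $p$ the matrix $\mathsf A$ is regular at $p$, and then so is $\nabla^{-1}$. For $a\in N^*$, $b\in N$ and a meromorphic differential $\mu$ on $\Gamma$ we can therefore define
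\begin{equation}\label{pair}
\{a,b\}_\mu=\sum_{p\in\Gamma}\res_p\ \mu\ a^T\circ\nabla^{-1}\circ b\ \in\Q .
\end{equation}
This does not depend on the basis, and $\{fa,b\}_\mu=\{a,fb\}_\mu=\{a,b\}_{f\mu}$ for $f\in F$.

\begin{lem}\label{lem-pair}
The pairing \eqref{pair} is sesquilinear over $\D$ and invariant. If $\mu\ne0$ and $\{a,b\}_\mu=0$ for all $b$, then $a$ is a torsion element.
\end{lem}
\begin{prf}
We have the identities of operators
\begin{equation}\label{ids}
\p\circ a^T=(\nabla a)^T+a^T\circ\nabla,\qquad \nabla\circ b=(\nabla b)+b\circ\p .
\end{equation}
They show that $a^T\nabla^{-1}b$ is sesquilinear up to the term $a^Tb$. This term lies in $\K\otimes F$, so it disappears from \eqref{pair} by the residue theorem. The invariance follows from $(\nabla^{-1})_t=[\nabla^{-1},\mathsf B]$.

Suppose that $\{a,fb\}_\mu=0$ for all $f\in F$, $b\in N$. Recall the converse of the residue theorem \cite[Ch.~II]{Se}. It says that a family of Laurent series $g_p$, almost all regular, with $\sum_p\res_pf\mu\,g_p=0$ for all $f\in F$, consists of the expansions of one element of $F$. We apply it to all $\C$-linear functionals of the series $a^T\nabla^{-1}b$. The poles are bounded by a fixed divisor, so these series are the expansions of one element of $\Q\otimes F$.

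Let $b$ run over a basis contained in $N$, and clear the denominators. We find $0\ne L\in\D$ such that, at a fixed point $p$, the row $L\circ a^T\nabla^{-1}$ consists of differential operators over $\K((z))$. By \eqref{ids} we get $(La)^T=K\circ\nabla$ for a row $K$ of differential operators. Comparing the orders, we obtain $La=0$.
\end{prf}

\section{Lax pairs and Hamiltonian structures}

\subsection{The main theorems}

Let $(A,B)$ be a Lax pair. Its coefficients lie in $\RR_F$ for a finite extension $F=\C(\Gamma)$ of $\C(\lambda)$. Any $\sigma\in\operatorname{Aut}(\FF/\C)$ transforms it to another Lax pair $(A^\sigma,B^\sigma)$, and we call this a change of the spectral parameter. Let $F_0\subset F$ be the fixed field of those $\sigma$ for which the two pairs are gauge equivalent. For a meromorphic differential $\mu$ on $\Gamma$ put
\begin{equation}\label{Sigma}
\Sigma_\mu=\sum_{p\in\Gamma}\res_p\ \mu\ \ell_A^\dagger\circ\nabla^{-1}\circ\ell_A\ \in\Mat_n(\Q).
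\end{equation}
Here the adjoint is taken with respect to the Killing form, and the residues are understood as in \eqref{pair}.

\begin{thm}\label{thm-main}
Let the system \eqref{sys} have a Lax pair and no characteristic integrals. Then $F_0=\C(\Gamma_0)$ for a finite cover of compact Riemann surfaces $\pi:\Gamma\to\Gamma_0$, and the following holds.
\begin{itemize}
\item[i)] The system is irreducible. Its recursion operators form a field, and there is a canonical isomorphism $f\mapsto R_f$ from $F_0$ onto this field.
\item[ii)] The Lie algebra $\g$ is unique, and the Lax pair is unique up to gauge transformations and changes of the spectral parameter.
\item[iii)] For every meromorphic differential $\nu\ne0$ on $\Gamma_0$, the operator $S_\nu=(\deg\pi)^{-1}\Sigma_{\pi^*\nu}$ is invertible. The map
\[
v\mapsto P_v=(S_{1/v})^{-1},\qquad 0\mapsto 0,
\]
is a linear bijection from the meromorphic vector fields on $\Gamma_0$ onto the invariant operators, and $P_{fv}=R_fP_v$.
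\item[iv)] Every $P_v$ is a Hamiltonian structure. So these are all the Hamiltonian structures of the system, and any two of them are compatible.
\end{itemize}
\end{thm}
We call $\Gamma_0$ the \emph{spectral curve} of the system.

\begin{thm}\label{thm-equiv}
For a system \eqref{sys} without characteristic integrals the following conditions are equivalent.
\begin{itemize}
\item[a)] The system has a Lax pair.
\item[b)] The system has two linearly independent Hamiltonian structures, is irreducible, and has no nonzero self-adjoint invariant operator.
\end{itemize}
\end{thm}
The last two conditions in b) cannot be omitted. Two uncoupled KdV equations form a reducible bihamiltonian system. The bihamiltonian equation $u_t=u_{xxx}$ has the self-adjoint invariant operator $P=1$.

For the rest of this section we assume that the system has no characteristic integrals.

\subsection{Commutation of recursion operators}

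\begin{prp}\label{prp-pi}
Let $\mathcal S$ be a simple quotient of the $\Q[\p_t]$-module $\T_\Q$. Then the division algebra $\Delta=\End\mathcal S$ is finite dimensional over its center.
\end{prp}

We first pass to pseudodifferential operators in a non-characteristic direction. Choose $c\in\C$ so that the symbol $\eta=\xi+c\tau$ of $\p_y=\p+c\,\p_t$ does not vanish on any line of $\Ch(\T)$. These lines are then given by equations $\tau=b_j\eta$. Put
\[
\PP=\K((\p_y^{-1})),\qquad\OO=\K[[\p_y^{-1}]].
\]
Let $N$ be the image of $\T$ in $\mathcal S$, with a good filtration $N_k$. It is finitely generated over $\K[\p_y]$ and has infinite dimension over $\K$. So
\[
\hat N=\PP\otimes_{\K[\p_y]}N
\]
is a nonzero $\PP[\p_t]$-module of finite dimension over $\PP$. For $e\in\Delta$ the quotient $(N+eN)/N$ is finite dimensional over $\K$. The functor $\PP\otimes_{\K[\p_y]}$ is exact and annihilates such modules. Hence $\hat N$ does not change when $N$ is replaced by $\sum_{e\in\Delta}eN$, and $\Delta$ acts on $\hat N$.

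A \emph{lattice} in a finite dimensional $\PP$-space is a finitely generated $\OO$-submodule $\Lambda$ that spans it. Every lattice is free over $\OO$. We call $\Lambda$ \emph{admissible} if it is stable under $\beta=\p_y^{-1}\p_t$. In this case $\beta$ induces a $\K$-linear operator on $\bar\Lambda=\Lambda/\p_y^{-1}\Lambda$. Let $W$ be a simple submodule of $\hat N$.

\begin{lem}\label{lem-const}
The module $W$ has an admissible lattice. If $e\in\End W$ preserves an admissible lattice $\Lambda$, then its eigenvalues on $\bar\Lambda$ lie in $\C$.
\end{lem}
\begin{prf}
Choose $k$ so that $N_{j+1}=N_j+\p_yN_j$ for $j\ge k$, and put $\Lambda_0=\OO N_k\subset\hat N$. Then $N_{k+j}$ maps into $\p_y^j\Lambda_0$ for $j\ge0$. So $\Lambda_0$ and $W\cap\Lambda_0$ are admissible lattices in $\hat N$ and $W$.

The module $\gr N$ is annihilated by a power $\chi(\eta,\tau)$ of $\prod(\tau-b_j\eta)$. Therefore $\chi(1,\beta)$ is zero on $\bar\Lambda_0$, and it maps every $\p_y^j\Lambda_0$ into $\p_y^{j-1}\Lambda_0$. It follows that $\chi(1,\beta)$ is nilpotent on $\bar\Lambda$, so the eigenvalues of $\beta$ on $\bar\Lambda$ are among the $b_j$.

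For a basis $w$ of $\Lambda$, written as a column, we have
\[
ew=(E_0+E_1\p_y^{-1}+\cdots)w,\qquad\p_tw=(B_1\p_y+B_0+\cdots)w .
\]
The first two terms of the identity $e\,\p_t=\p_t\,e$ give
\[
[B_1,E_0]=0,\qquad\p_t(E_0)=B_1\,\p_y(E_0)+[B_1,E_1]+[B_0,E_0].
\]
Choose the basis so that $E_0$ and $B_1$ are block diagonal, and each pair of blocks is upper triangular with single eigenvalues $f$ and $b$. The trace of the corresponding block of the second equation gives $\p_tf=b\,\p_yf$. If $f\notin\C$, then $df$ is a characteristic integral. The lemma is proved.
\end{prf}

\begin{lem}\label{lem-comm}
The division algebra $\End W$ is commutative.
\end{lem}
\begin{prf}
Let $0\ne e\in\End W$, and let $\Lambda$ be an admissible lattice. We claim that $e$ or $e^{-1}$ preserves an admissible lattice. The vectors $w$ whose orbit $\{e^kw\}_{k\ge0}$ lies in a lattice form a submodule of $W$. If it is $W$, then $e$ preserves the admissible lattice $\sum_{k\ge0}e^k\Lambda$. Otherwise it is zero, and the admissible lattices $\Lambda^{(k)}=\bigcap_{j=0}^ke^{-j}\Lambda$ have zero intersection. The space $\Lambda$ is an inverse limit of finite dimensional $\K$-spaces, so by linear compactness $\Lambda^{(k)}\subset e\Lambda$ for some $k$. Then $e^{-1}\Lambda^{(k)}=\Lambda^{(k+1)}\subset\Lambda^{(k)}$, which proves the claim.

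For a lattice $\Lambda'\subset\Lambda\cap e\Lambda$ put
\[
\val(e)=\dim_\K(\Lambda/\Lambda')-\dim_\K(e\Lambda/\Lambda'),\qquad\val(0)=\infty .
\]
This integer does not depend on the lattices, and $\val(ee')=\val(e)+\val(e')$. By the claim, $\val(e)\ge0$ if and only if $e$ preserves an admissible lattice. In that case $1+e$ preserves it too. Hence $\val$ is a discrete valuation.

If $\val(e)\ge0$, then Lemma \ref{lem-const} gives $f\in\C$ with $\val(e-f)>0$. So either $\End W=\C$, or every element can be approximated to arbitrary order by complex Laurent polynomials in one element of minimal positive valuation. In both cases all commutators vanish.
\end{prf}

\begin{prfn}{Proposition \ref{prp-pi}}
The sum of the submodules of $\hat N$ isomorphic to $W$ is isomorphic to $W^r$ for some $r$, and it is stable under $\Delta$. So $\Delta$ embeds in $\Mat_r(\End W)$, and by Lemma \ref{lem-comm} it satisfies a polynomial identity. By Kaplansky's theorem \cite{Kap}, such a division algebra is finite dimensional over its center.
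\end{prfn}

\subsection{The spectral curve}

Let $(A,B)$ be a Lax pair over $F$. Put $M=\g\otimes\RR$ and $M_F=\g\otimes\RR_F$.

\begin{lem}\label{lem-soc}
i) $M$ is the unique minimal nonzero $\D_2\otimes\FF$-submodule of $M_\Q$. The $\Q[\p_t]\otimes\FF$-module $M_\Q$ is simple and its endomorphisms are the elements of $\FF$. The same holds for $M_F$, with $F$ in place of $\FF$.

ii) The space $\mathcal M=(M_F)_\Q$ is finite dimensional over $\Q$.
\end{lem}
\begin{prf}
By Lemma \ref{lem-adj} the modules $M$ and $M_F$ are simple and have only scalar endomorphisms. Their torsion is a submodule, which is proper by (L2), so it vanishes. Every nonzero $\D$-submodule of $M_\Q$ meets $M$, and i) follows.

For $m\in M_F$ the elements $\nabla^km$ are linearly dependent over $\K[\lambda]$. So $m$ is annihilated by a nonzero element of $\D[\lambda]$, and $\Q[\lambda]m$ is finite dimensional over $\Q$. Nonzero elements of $\C[\lambda]$ act on this space injectively, hence bijectively. Since $M_F$ is finitely generated over $\K\otimes\C(\lambda)$, finitely many such spaces span $\mathcal M$.
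\end{prf}

\begin{prfn}{Theorem \ref{thm-main} i), ii)}
We regard $\mathcal M$ as a $\Q[\p_t]$-module, and $\T_\Q$ as its submodule via $C$. Let $\mathcal S\subset\mathcal M$ be a simple submodule. Lemma \ref{lem-soc} gives $\mathcal M=\sum_{f\in F}f\mathcal S$, so $\mathcal M\cong\mathcal S^m$ for some $m$. In particular $\mathcal S$ is a quotient of $\T_\Q$.

By Proposition \ref{prp-pi}, $\mathcal E=\End\mathcal M$ is a simple algebra of finite dimension over its center $Z$. The centralizer of $F$ in $\mathcal E$ is $F$. Hence $Z\subset F$ and $[F:Z]<\infty$. Every submodule of $\mathcal M$ is the image of an idempotent, so it is stable under $Z$ and its endomorphisms are $Z$-linear.

Now we extend the scalars. We have
\[
\FF\otimes_Z\mathcal M=\bigoplus_\sigma M^\sigma_\Q ,
\]
where $\sigma$ runs over the $Z$-embeddings $F\to\FF$, and $M^\sigma$ is the adjoint module of $(A^\sigma,B^\sigma)$. The simple algebra $\FF\otimes_Z\mathcal E$ acts on this sum and contains the projections onto the summands. So for each $\sigma$ there is a nonzero homomorphism $M_\Q\to M^\sigma_\Q$. By Lemma \ref{lem-soc} it restricts to an isomorphism $M\to M^\sigma$. By Lemma \ref{lem-adj} a multiple $\phi_\sigma$ of it is a gauge transformation, and Lemma \ref{lem-C} gives
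\begin{equation}\label{diag}
C^\sigma=\phi_\sigma\,C .
\end{equation}

The inclusion of $\FF\otimes_Z\T_\Q$ in the direct sum has the components $C^\sigma$. By \eqref{diag} the single component $C$ is already injective. Since $M_\Q$ is simple, we obtain an isomorphism
\begin{equation}\label{iso}
C:\ \FF\otimes_Z\T_\Q\ \xrightarrow{\ \sim\ }\ M_\Q .
\end{equation}
Submodules and endomorphisms of $\T_\Q$ are compatible with $Z$. So \eqref{iso} and Lemma \ref{lem-soc} imply that $\T_\Q$ is simple and $\End\T_\Q=Z$. For $f\in Z$ we define $R_f$ by $f\theta=R_f^\dagger\theta$, that is,
\begin{equation}\label{eig}
\sum_j(R_f^\dagger)_{ij}\,C_j=f\,C_i\quad\mbox{in }M_\Q.
\end{equation}

We have seen that an automorphism $\sigma$ of $\FF$ that fixes $Z$ gives a gauge equivalent pair. Conversely, if it gives a gauge equivalent pair, then \eqref{diag} holds, and \eqref{eig} shows that $\sigma(f)=f$ for $f\in Z$. Thus $Z=F_0$, and i) is proved.

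Two Lax pairs give two embeddings of the field $\End\T_\Q$ in $\FF$, and $\FF$ is algebraic over both images. After a change of the spectral parameter the embeddings coincide. Then both adjoint modules are isomorphic to the minimal submodule of the left hand side of \eqref{iso}, and ii) follows from Lemma \ref{lem-adj}.
\end{prfn}

\subsection{Hamiltonian structures}

\begin{prfn}{Theorem \ref{thm-main} iii)}
We identify $M_F^*$ with $M_F$ by the Killing form. In terms of operators, \eqref{char} reads $\ell_A=C+\nabla\circ\gamma$, where $C=(C_1,\dots,C_n)$ and $\gamma$ is a differential operator. Since $\nabla^\dagger=-\nabla$, we get
\[
\ell_A^\dagger\nabla^{-1}\ell_A=C^\dagger\nabla^{-1}C+\bigl(C^\dagger\gamma-\gamma^\dagger C-\gamma^\dagger\nabla\gamma\bigr).
\]
The term in parentheses has entries in $\D\otimes F$, so it does not contribute to \eqref{Sigma}. Hence
\[
(\Sigma_\mu)_{ij}=\{C_i,C_j\}_\mu .
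\]
By Lemma \ref{lem-pair}, $\Sigma_\mu$ satisfies \eqref{invS}. It is skew-adjoint, and \eqref{eig} gives $\Sigma_{f\mu}=\Sigma_\mu R_f$ for $f\in F_0$. The module $M_F=F\,C(\T)$ has no torsion, so the same lemma shows that $\Sigma_\mu\ne0$ for some $\mu$.

We claim that $\Sigma_\mu$ depends only on the trace of $\mu$ with respect to $\pi$. Let $w\in F_0$ be a local parameter at $q\in\Gamma_0$, and write $\mu=g\,dw$. Extend the expansion at $q$ to an embedding of $\FF$ in the field of Puiseux series in $w$. The sum of the residues at the points over $q$ is the coefficient of $w^{-1}$ in
\[
\sum_\sigma\sigma(g)\,(C^\dagger\nabla^{-1}C)^\sigma .
\]
By \eqref{diag} the second factor does not depend on $\sigma$, and the claim follows. Thus $\Sigma_\mu=S_{\Tr\mu}$.

So $S_\nu\ne0$ for some differential $\nu$ on $\Gamma_0$. The kernel of an invariant form is a submodule of $\T_\Q$, so this $S_\nu$ is invertible. Then $S_{f\nu}=S_\nu R_f$ is invertible for all $f\neq0$, and $P_{fv}=R_fP_v$. In particular $v\mapsto P_v$ is linear and injective. If $P$ is any invariant operator, then $PS_\nu$ is a recursion operator by \eqref{inv} and \eqref{invS}. Hence $P=R_fP_{1/\nu}$ for some $f\in F_0$.
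\end{prfn}

Fix a finite set $\Gamma_{\rm sing}\subset\Gamma$ that contains the poles of $A,B$ and the ramification points of $\pi$. We call a differential $\mu$ on $\Gamma$ \emph{elementary} if its poles $p_1,\dots,p_k$ are simple and lie outside $\Gamma_{\rm sing}$, and $\mu\,\ell_A^\dagger\nabla^{-1}\ell_A$ is regular at the points of $\Gamma_{\rm sing}$. Then
\begin{equation}\label{elem}
\Sigma_\mu=\sum_{j=1}^kc_j\ \ell_{A_j}^\dagger\nabla_j^{-1}\ell_{A_j},
\end{equation}
where $c_j=\res_{p_j}\mu$, and $A_j,B_j,\nabla_j$ denote the values of $A,B,\nabla$ at $p_j$.

\begin{lem}\label{lem-closed}
If the operator \eqref{elem} is invertible, then its inverse satisfies the Jacobi identity.
\end{lem}
\begin{prf}
Choose $U\in\Mat_n(\D)$, invertible over $\Q$, so that all the operators $K_j=\nabla_j^{-1}\ell_{A_j}U$ are differential. Then $\Sigma_\mu^{-1}=UV^{-1}$ with $V=\sum c_j\ell_{A_j}^\dagger K_j$. We treat each summand separately and omit the index $j$. In the notation of \eqref{jac} put $y_a=K\phi_a$. Then $D_aA=\nabla y_a$, and the contribution to $\int\xi_a\cdot Y\,dx$ is $c\int\la y_a,D_YA\ra\,dx$. We have
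\[
\int\bigl(D_1(\xi_2)\cdot Y_3+\xi_2\cdot D_3Y_1\bigr)dx=D_1\!\int\xi_2\cdot Y_3\,dx-\int\xi_2\cdot(D_1Y_3-D_3Y_1)\,dx .
\]
So the contribution to this expression is $c$ times
\begin{align*}
&\int\bigl(\la D_1y_2,D_3A\ra+\la y_2,D_3D_1A\ra\bigr)dx\\
&\qquad=\int\bigl(\la D_1y_2,\nabla y_3\ra-\la D_3y_1,\nabla y_2\ra+\la\nabla y_3,[y_1,y_2]\ra\bigr)dx .
\end{align*}
In the cyclic sum the first two terms cancel, and the third one gives the total derivative $\p\la y_3,[y_1,y_2]\ra$.
\end{prf}

\begin{prfn}{Theorem \ref{thm-main} iv)}
Let $D$ be an effective divisor on $\Gamma_0$ of large degree, with large multiplicities at the points of $\pi(\Gamma_{\rm sing})$. Let $\mathcal V$ be the finite dimensional space of vector fields whose poles are bounded by $D$. By the Riemann--Roch and Bertini theorems, a generic $v\in\mathcal V$ has polar divisor $D$ and only simple zeros. Then $\pi^*(1/v)$ is elementary, so $P_v$ satisfies the Jacobi identity by Lemma \ref{lem-closed}.

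We can write all the $P_v$, $v\in\mathcal V$, as $U_vV^{-1}$ with a common denominator $V$ and with $U_v$ linear in $v$. The expression \eqref{jac} is then quadratic in $v$, so it vanishes on the whole of $\mathcal V$. Every meromorphic vector field lies in such a space. The theorem is proved.
\end{prfn}

We now show that the system can be written in the Hamiltonian form of \cite{DSK} for these structures.

\begin{prp}\label{prp-ham}
There are infinitely many linearly independent Hamiltonian structures $P_v=UV^{-1}$ for which the system has the form
\[
u_t=U\phi,\qquad V\phi=\xi,\qquad\ell_\xi=\ell_\xi^\dagger,\qquad\phi,\xi\in\K^n .
\]
\end{prp}
The Helmholtz condition $\ell_\xi=\ell_\xi^\dagger$ means that $\xi=\delta H/\delta u$ for a local functional $H$, whose density is found by quadratures. It may happen that $H=0$. Then the flow belongs to the nonlocal part of $P_v$, like the structure flow of a Jacobi structure.
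\medskip

\begin{prf}
For any $k$ we can find points $p_1,\dots,p_k\notin\Gamma_{\rm sing}$ with distinct images in $\Gamma_0$ such that the evaluation of $C$ at these points maps $\T$ onto $(\g\otimes\K)^k$. Indeed, the kernel $\T'$ of the evaluation at the first $k-1$ points is a nonzero submodule. By (L2) we have $F\,C(\T')=M_F$, so almost any $p_k$ will do. The dimension of the space of elementary differentials $\mu$ with poles among these points tends to infinity with $k$. For those with a pole $\Tr\mu\ne0$, so we obtain arbitrarily many linearly independent $S_{\Tr\mu}$. Their inverses span a space of infinite dimension, because the vector fields $1/\Tr\mu$ have arbitrarily many zeros.

Consider the operator
\[
\Xi(Y,y_1,\dots,y_k)=(\ell_{A_j}Y-\nabla_jy_j)_{j=1}^k
\]
as a map of free right $\D$-modules. By \eqref{char} and the choice of the points it is surjective, so it splits. Its kernel is free of rank $n$. Let the columns of $(U,K_1,\dots,K_k)$ be a basis of the kernel. Then $K_j=\nabla_j^{-1}\ell_{A_j}U$, so $U$ is invertible over $\Q$ and $\Sigma_\mu^{-1}=UV^{-1}$ as in Lemma \ref{lem-closed}.

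Since $\Xi$ splits, every solution of $\Xi=0$ over $\K$ has the form $Y=U\phi$, $y_j=K_j\phi$. By the zero curvature condition $(X,B_1,\dots,B_k)$ is a solution. This gives $X=U\phi$ and $\xi=V\phi=\sum c_j\ell_{A_j}^\dagger B_j$. Finally, \eqref{lin} reads $(\ell_A)_t+\ad B\circ\ell_A+\ell_A\ell=\nabla\circ\ell_B$, and therefore
\[
\ell_\xi-\ell_\xi^\dagger=\sum_jc_j\bigl(\ell_{A_j}^\dagger\ell_{B_j}-\ell_{B_j}^\dagger\ell_{A_j}\bigr)=(\Sigma_\mu)_t+\ell^\dagger\Sigma_\mu+\Sigma_\mu\ell=0 .
\]
The proposition is proved.
\end{prf}

\subsection{From bihamiltonian structures to Lax pairs}

To prove Theorem \ref{thm-equiv} we need two more consequences of the absence of characteristic integrals.

\begin{lem}\label{lem-fg}
Let $N$ be a quotient of the $\D_2\otimes\C(\lambda)$-module $\T\otimes\C(\lambda)$ which has finite rank over $\RR_0=\K\otimes\C(\lambda)$. Then $N$ is finitely generated over $\RR_0$.
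\end{lem}
\begin{prf}
The maximal ideals of $\RR_0$ are generated by the elements $\lambda-f$ with $f\in\K\setminus\C$. The support of $\gr N$ over $\RR_0[\xi,\tau]$ lies in $\operatorname{Spec}\RR_0\times\Ch(\T)$. Suppose that one of its components is not contained in $\xi=\tau=0$. Since the rank is finite, this component does not dominate $\operatorname{Spec}\RR_0$. So its ideal is $(\lambda-f,\ a\xi+b\tau)$, where $a\xi+b\tau=0$ is a line of $\Ch(\T)$. By Gabber's theorem $a\,\p f+b\,\p_tf=0$, and $df$ is a characteristic integral. Thus the support lies in $\xi=\tau=0$, which proves the lemma.
\end{prf}

\begin{lem}\label{lem-flat}
Let $\gamma\in\Mat_r(\Omega^1\otimes\FF)$ satisfy $d\gamma+\gamma\wedge\gamma=0$, and let $N=\RR^r$ be the connection with $\nabla=\p+\gamma(\p)$, $\nabla_t=\p_t+\gamma(\p_t)$. If $\Ch(N')\subset\Ch(\T)$ for all finitely generated $\D_2$-submodules $N'\subset N$, then $N$ has a nonzero $\D_2$-submodule of finite dimension over $\K$.
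\end{lem}
\begin{prf}
The operators $\nabla_{i,s}=\p_{i,s}+\gamma(\p_{i,s})$ commute, and
\[
\nabla=\sum\p(u^{i,s})\nabla_{i,s},\qquad\nabla_t=\sum\p_t(u^{i,s})\nabla_{i,s}.
\]
Fix $0\ne m\in\C^r$, and take any $s_0$ with $\gamma(\p_{i,s})=0$ for $s>s_0$. Let $N'_k$ be the $\K$-span of the vectors obtained from $m$ by applying at most $k$ operators $\nabla_{i,s}$. The operators with $s>s_0$ annihilate these vectors. So $N'=\bigcup N'_k$ is a $\D_2$-submodule. It is also a module with a good filtration over the ring $\K[\p_{i,s}:s\le s_0]$.

The poles in the spectral parameter of the elements of $N'_k$ are bounded by $k$ times a fixed divisor, so $\dim_\K N'_k=O(k)$. Suppose that $N'$ has infinite dimension. Then the support of $\gr N'$ is a nonempty finite union of lines $\K\alpha$, $\alpha\in\Omega^1$, which do not depend on $s_0$. By Gabber's theorem the vector fields annihilated by $\alpha$ are closed under the commutator, so $\alpha\wedge d\alpha=0$.

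By Lemma \ref{lem-forms} we have $\alpha(\p)\ne0$ for each of these lines. Hence $\gr N'$ is finitely generated over $\K[\xi]$, and $\Ch(N')$ is the union of the lines spanned by the vectors $(\alpha(\p),\alpha(\p_t))$. So each $\alpha$ is a characteristic integral, which is a contradiction.
\end{prf}

\begin{prfn}{Theorem \ref{thm-equiv}}
Theorem \ref{thm-main} shows that a) implies b). Assume b), and put $E=\End\T_\Q$.

If $P\ne0$ is invariant, then $\p_t(P\theta)=\ell P\theta$. So the entries of $P\theta$ span a submodule of $\T_\Q$, and $P$ is invertible. The ratio of the two Hamiltonian structures shows that $E\ne\C$. Every invariant $P$ is skew-adjoint, since $P+P^\dagger$ is invariant too. Fix such a $P\ne0$. For each recursion operator $R$ the operator $RP$ is invariant, so $RP=PR^\dagger$. Applying this to a product of two recursion operators, we see that $E$ is a commutative field. Moreover, the invariant form on $\T_\Q$ with the matrix $P^{-1}$ satisfies
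\begin{equation}\label{bal}
(ea,b)=(a,eb),\quad e\in E.
\end{equation}

We first construct a connection. Take $\lambda\in E\setminus\C$. It is transcendental over $\C$. The elements $\lambda^k\theta_i$ are linearly dependent over $\Q$, so each $\theta_i$ is annihilated by a nonzero element of $\D[\lambda]$. Thus $\C(\lambda)\T\subset\T_\Q$ has finite rank, and by Lemma \ref{lem-fg} it is a connection over $\K\otimes\C(\lambda)$. Let $N_0$ be a simple submodule of it.

Any two nonzero $\D_2$-submodules of $\T_\Q$ have a nonzero intersection, because $\T_\Q$ is simple. So $N_0$ is the unique minimal $\D_2\otimes\C(\lambda)$-submodule of $\T_\Q$, and it is stable under $E$. Since $(N_0)_\Q=\T_\Q$, we have $\End N_0=E$. Therefore $E$ is finite over $\C(\lambda)$, and we embed it in $\FF$. By the density theorem $N=\FF\otimes_EN_0$ is a simple connection over $\RR$. As a $\D_2$-module, it is a direct sum of copies of $N_0\subset\sum_{e\in E}e\T$. Hence
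\begin{equation}\label{two}
\begin{array}{l}
N\mbox{ has no torsion, and }\Ch(N')\subset\Ch(\T)\\
\mbox{for every finitely generated $\D_2$-submodule }N'\subset N .
\end{array}
\end{equation}

Next we show that $N$ is self-dual. Lemma \ref{lem-pair} gives a nonzero pairing $\{a,b\}_\mu$ of $a\in N_0$ and $b\in N_0^*$, where the dual is taken over $\RR_E$. It can be written uniquely as $(a,j(b))$ with $j(b)\in\T_\Q$. By \eqref{bal}, $j$ is a nonzero homomorphism of $\D_2\otimes E$-modules. Since $N_0^*$ is simple, $j$ maps it isomorphically onto $N_0$.

So the Galois group $G$ of $N$ is connected and has a faithful irreducible self-dual representation. Hence it is semisimple. Write $\Lie G=\bigoplus\g_j\otimes\FF$ with simple $\g_j$. The representation is then a tensor product of representations $V_j$ of the $\g_j$. By Lemma \ref{lem-gal} there are full pairs $(A_j,B_j)$ with values in $\g_j\otimes\RR$ such that $N$ is the tensor product of the connections that they define on the $V_j\otimes\RR$.

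Suppose that none of them is a Lax pair. Then each one is of type b) or c) of Lemma \ref{lem-tri}. In the case b), after composing the gauge transformation with a constant automorphism, we may assume that it lies in the adjoint group. By Lemma \ref{lem-gal} i) it lifts to the simply connected group, so it acts on $V_j\otimes\RR$. Collecting the factors of each type, we get
\[
N\cong W\otimes_\K N_1 .
\]
Here $W\ne0$ is a $\D_2$-module of finite dimension over $\K$, and $N_1$ is defined by a flat form $\gamma$ as in Lemma \ref{lem-flat}. By \eqref{two} this lemma applies to $N_1$. So $N_1$, and hence $N$, has a nonzero submodule of finite dimension over $\K$. This contradicts the absence of torsion. The theorem is proved.
\end{prfn}

\begin{rmk}
The proof of b) $\Rightarrow$ a) does not use the Jacobi identity. Under the other conditions of b), any two linearly independent invariant operators are automatically Hamiltonian and compatible.
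\end{rmk}

\subsection{Reciprocal transformations}

A general reciprocal transformation is defined by two conservation laws,
\[
d\tilde x=\rho_1dx+\sigma_1dt,\qquad d\tilde t=\rho_2dx+\sigma_2dt,
\]
where $\rho_a,\sigma_a\in\K$, $\p_t\rho_a=\p\sigma_a$ and $\rho_1\sigma_2\neq\rho_2\sigma_1$. It determines commuting derivations $\tilde\p,\tilde\p_t$ by $\p=\rho_1\tilde\p+\rho_2\tilde\p_t$, $\p_t=\sigma_1\tilde\p+\sigma_2\tilde\p_t$. The exchange of $x$ and $t$ is a special case. We assume that the transformed system is again written in evolutionary form. This means that there are $\tilde u^1,\dots,\tilde u^{\tilde n}\in\K$ whose $\tilde\p$-derivatives are new jet variables for the same $\K$ and $\Omega^1$. The numbers $n$ and $\tilde n$ may differ.

\begin{cor}
If a system without characteristic integrals has a Lax pair, then the same is true for its reciprocal transform, and the two systems have the same spectral curve. In particular, their Hamiltonian structures are in a canonical linear bijection.
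\end{cor}
\begin{prf}
The filtered ring $\D_2$ is the same for both systems. So is the $\D_2$-module
\[
\Omega'=\{\alpha\in\Omega^1\mid\alpha(\p)=\alpha(\p_t)=0\},
\]
which has finite codimension in $\Omega^1$. The module $\Omega^1$ is the cokernel of $\p_t-\ell$, and $\T$ is the cokernel of the adjoint operator. Each of them is obtained from the other by the functor $\operatorname{Ext}^1(\,\cdot\,,\D_2)$, which does not increase the characteristic variety \cite{Bj}. Hence $\Ch(\T)=\Ch(\Omega')$. Also $\T_\Q$ is dual to $\Omega^1_\Q$, so the system is irreducible if and only if all nonzero submodules of $\Omega'$ have finite codimension.

Thus the new system is irreducible and has no characteristic integrals. The connection $A\,dx+B\,dt$ is a full pair for it, and the alternatives b), c) of Lemma \ref{lem-tri} have the same meaning for both systems. So it is a Lax pair of the new system, and the field $F_0$ is unchanged.
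\end{prf}

\section{Examples}

\subsection{Jacobi structures of the KdV equation}

The KdV equation $u_t=6uu_x-u_{xxx}$ has no characteristic integrals by Lemma \ref{lem-sep}. It has the Hamiltonian structures
\[
P_0=\p,\qquad P_1=u\,\p+\tfrac12u_x-\tfrac14\p^3
\]
and the recursion operator $R=P_1P_0^{-1}$. In this subsection we write $P_k=R^kP_0$. The spectral problem $\psi_{xx}=(u-\lambda)\psi$ gives a zero curvature pair with $A=-e-(u-\lambda)f$, where $e,h,f$ is the standard basis of $\mathfrak{sl}_2$. We find
\[
C=-f,\quad\nabla C=h,\quad\nabla^2C=2e-2(u-\lambda)f,\quad(P_1-\lambda P_0)\,C=0 .
\]
So (L1) holds. Give $\lambda^j\nabla^iC$ $(i=0,1,2)$ the weight $2j+i$. Then the highest weight in $\nabla^kC$ is $k$, so (L2) holds. Since $R^\dagger C=\lambda C$, we have $F_0=\C(\lambda)$. By Theorem \ref{thm-main} the Hamiltonian structures of the KdV equation are exactly the operators $v(R)P_0$ with $v\in\C(\lambda)$.

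A scalar Jacobi structure of finite order \cite{LZ,LSV} is a Hamiltonian operator of the form
\begin{equation}\label{jform}
P=L+u_x\,\p^{-1}\circ w+w\,\p^{-1}\circ u_x,\qquad L\in\D,\quad w\in\K .
\end{equation}
The following proposition confirms the conjecture of \cite[Section 4.1]{LZ} for such structures. We do not consider the infinite formal series that are also allowed there.

\begin{prp}
The Hamiltonian structures of the KdV equation that have the form \eqref{jform} are the linear combinations of $P_0,P_1,P_2,P_3$.
\end{prp}
\begin{prf}
Let $P=v(R)P_0$ have the form \eqref{jform}. Then $\D P\theta$ has dimension at most two over $\K$ modulo $\T$. On the other hand $C(P\theta)=v(\lambda)h$, and the elements of $C(\T)$ are polynomial in $\lambda$. The elements $h,\nabla h,\nabla^2h$ are linearly independent at every finite value of $\lambda$. So $v$ has no finite poles.

Let $v=\sum_{k\le m}v_k\lambda^k$ with $v_m\ne0$. By \cite{EOR,MN} the nonlocal part of $P$ is
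\[
-\frac14\sum_{i,j\ge0}v_{i+j+2}\,X_i\,\p^{-1}\circ X_j ,
\]
where $X_j=R^ju_x$ are the linearly independent flows of the KdV hierarchy. For $m\ge2$ this tensor has rank $m-1$, while the tensor in \eqref{jform} has rank at most two. Hence $m\le3$. The same formula shows that all these operators have the form \eqref{jform}.
\end{prf}

\subsection{Reductions of the AKNS systems}

Let a system have a zero curvature pair with
\[
A=\lambda a+U(u^1,\dots,u^n),
\]
where $a\in\g$ is semisimple and $U$ parametrizes an arbitrary submanifold of $[a,\g]$. The elements $C_i=\p U/\p u^i$ are linearly independent and take values in $[a,\g]$, where $\ad a$ is invertible. Since
\[
\nabla^kC_i=\lambda^k(\ad a)^kC_i+O(\lambda^{k-1}),
\]
the condition (L2) always holds. So if (L1) holds and the system satisfies the condition of Lemma \ref{lem-sep}, then it is bihamiltonian. We do not need to know that the submanifold is the fixed set of a reduction group \cite{Mik}, or that it is compatible with any Poisson bracket.

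For $\g=\mathfrak{sl}_2$ and $A=\lambda h+q\,e+r\,f$ we have $C_1=e$, $C_2=f$ and $\nabla C_1=2\lambda e-rh$, so (L1) holds. This is the case of the nonlinear Schr\"odinger system. On the submanifold $r=q$, which carries the modified KdV equation, the change $\lambda\mapsto-\lambda$ is a gauge transformation. So here $F_0$ is a proper subfield of $\C(\lambda)$, which illustrates the role of the cover $\pi$.

\section{Conclusion}

For systems without characteristic integrals we have identified the existence of a Lax pair with a property of the Hamiltonian structures, and we have described all these structures by one Riemann surface. Several questions remain open.

The operators $P_v$ are nonlocal in general. For the KdV equation the local structures and the Jacobi structures are singled out by bounds on the poles of $v$. It would be useful to have such a description for an arbitrary system, and to know how the bounds change under reciprocal transformations.

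Our results do not cover systems with characteristic integrals, systems that depend explicitly on $x$ or $t$, or formal dispersive deformations. We have also left aside the irreducible bihamiltonian systems that have a self-adjoint invariant operator. We expect them to be linearizable, but we have not proved this.

Finally, a third common definition of integrability is the existence of infinitely many local symmetries \cite{MSS}. We do not know whether, under similar non-degeneracy conditions, it implies the existence of a Lax pair for systems with any number of components.

\end{document}
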